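\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\bc}{\beta_{\mathrm c}}
\newcommand{\Kc}{K_{\mathrm c}}
\newcommand{\fr}{\mathrm f}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Convergent expansion for disordered Ising ferromagnets\\ up to the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ising model on $\Z^d$, $d\ge2$, with quenched i.i.d.\ non--negative couplings. For every law of the couplings we prove that the phase transition is sharp: above the critical temperature of the disordered system, the averaged influence of the boundary decays exponentially. It follows that the expansion of the logarithm of the partition function, obtained by Bertini, Cirillo, and Olivieri in two dimensions when supercritical couplings are rare, holds in the whole paramagnetic phase, in any dimension and external field, as soon as the couplings are integrable. It fails in the ordered phase. If all moments are finite, the free energy is infinitely differentiable, and not analytic at zero field, throughout the Griffiths phase. The main tool is a bound, valid on every graph, on the deviations of a quenched correlation in terms of its average at a nearby temperature.
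\end{abstract}

\noindent\textbf{MSC2020.} 82B44, 82B20, 60K35.

\noindent\textbf{Keywords and phrases.} Random ferromagnets, Sharp phase transition, Effective potential, Griffiths phase.

\section{Introduction and main results}\label{s:int}

A ferromagnet with quenched random couplings has two natural transition temperatures. The lower one marks the onset of spontaneous magnetization. The higher one is the critical temperature of the homogeneous system in which every coupling takes its largest possible value. Between them lies the \emph{Griffiths phase}: the system as a whole is paramagnetic, yet it contains ordered islands of every size. The standard example is the diluted model, whose couplings take the values $0$ and $1$. There the islands prevent the free energy from being analytic in the magnetic field \cite{Gr,Su}, and so no ordinary cluster expansion can converge.

Several methods control a part of this phase. Fr\"ohlich and Imbrie \cite{FI} introduced a multi--scale expansion, which converges when couplings outside the high temperature range are rare. Von Dreifus, Klein, and Perez \cite{DKP} proved exponential decay and infinite differentiability at high temperature or strong field. Random--cluster comparisons give bounds on the critical temperature \cite{ACCN}, and exponential decay in a non--trivial portion of the Griffiths phase is proven in \cite{ACCMM}. A finite--size criterion for such a decay is given in \cite{CCFS}.

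Our starting point is the theorem of Bertini, Cirillo, and Olivieri \cite{BCO}, which concerns bounded couplings in $d=2$ at zero field. Let $\Kc$ be the critical coupling of the homogeneous model. They show that for each $b<\Kc$ there is $q_0(b)>0$ with the following property. If a coupling exceeds $b$ with probability at most $q_0(b)$, then the logarithm of the partition function is the sum of two effective potentials, one of almost surely finite range and one with uniform exponential decay. They also record the conjecture that the free energy is smooth but not analytic for general laws giving small positive probability to supercritical couplings.

All these results rest on a quantitative hypothesis. The purpose of this paper is to replace it by the sole assumption that the temperature is above the critical temperature of the disordered system. To do so one has to exclude an intermediate phase with no magnetization and slow decay of correlations. For homogeneous couplings this is the sharpness theorem of Aizenman, Barsky, and Fern\'andez \cite{ABF}, see also \cite{DT,DRT}. Those proofs use the fact that all sites are equivalent, which is false in a fixed environment. Averaging over the environment restores the symmetry but destroys the Markov property, see \cite{W}. The recent sharpness theorem of Panagiotis and Veitch \cite{PV} allows random couplings which are themselves part of the Gibbs measure, rather than quenched. For weak disorder in the plane, interfaces at the critical point are studied in \cite{OA}. We know of no earlier proof of sharpness for general quenched couplings, or for the diluted model on $\Z^d$.

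The obstacle is the presence of exceptional sites, at which the influence of the boundary is much larger or much smaller than its average. We show that, after an arbitrarily small change of temperature, they are rare enough to be discarded by a union bound (Proposition~\ref{t:key}). This leaves two possibilities. If the averaged influence decays more slowly than any power, then it does so at every site, and this forces long--range order at any lower temperature. If it is polynomially small on some large scale, then it is small at all sites of a much larger box, and this forces exponential decay at any higher temperature.

\medskip
Let $d\ge2$. We write $|x|$ for the supremum norm on $\Z^d$, $\diam$ for the corresponding diameter, $B_n(x):=\{y:|y-x|\le n\}$, and $B_n:=B_n(0)$. A \emph{bond} is a pair $e=\{x,y\}$ of nearest neighbors, and $\sigma_e:=\sigma_x\sigma_y$. Under $\PP$, with expectation $\EE$, the couplings $J_e$ are i.i.d.\ with values in $[0,\infty)$. Their essential supremum is $J_{\max}\le\infty$. Given $\beta>0$, $h\in\R$, a finite $\Lambda\subset\Z^d$, and $\tau\in\{-1,+1\}^{\Z^d}$, we set
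\begin{equation}\label{Z}
Z_\Lambda(\tau,J):=\sum_{\sigma:\ \sigma=\tau\text{ on }\Lambda^{\mathrm c}}
\exp\Big\{\beta\sum_{e\cap\Lambda\ne\emptyset}J_e\sigma_e+h\sum_{x\in\Lambda}\sigma_x\Big\}
\end{equation}
and denote by $\av{\cdot}^\tau_\Lambda$ the associated Gibbs expectation. The superscript $\fr$ stands for free boundary conditions, in which only the bonds $e\subset\Lambda$ are kept. At $h=0$ we define
\begin{equation}\label{M}
M_{x,n}:=\av{\sigma_x}^+_{B_n(x)},\qquad m_n(\beta):=\EE M_{0,n},\qquad
\bc:=\sup\Big\{\beta:\lim_{n\to\infty}m_n(\beta)=0\Big\}.
\end{equation}
By the Griffiths inequalities $M_{x,n}$ decreases in $n$ and increases in the couplings. Thus $\bc\in(0,\infty]$ is the threshold for spontaneous magnetization. Its value for $J\equiv1$ is $\Kc=\Kc(d)$.

\begin{theorem}\label{t:sharp}
Let the law of the couplings be arbitrary. If $\beta<\bc$, there are $C,c>0$ such that $m_n(\beta)\le Ce^{-cn}$ for all $n$. If $\beta\ge\bc$, then $m_n(\beta)\ge\varepsilon_d(2n+1)^{-d}$ for all $n\ge2$, where $\varepsilon_d:=(2de)^{-5^d}$.
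\end{theorem}

\begin{theorem}\label{t:exp}
Let $\EE J_e<\infty$ and $\beta<\bc$. There are constants $\alpha,C>0$ and random variables $r_x=r_x(J)$, $x\in\Z^d$, such that
\begin{equation}\label{tail}
\PP(r_x>n)\le Ce^{-\alpha n}\qquad\text{for all }x\text{ and }n
\end{equation}
and, for each $h\in\R$, there are measurable functions $\Psi_{X,\Lambda}(\tau,J)$ and $\Phi_{X,\Lambda}(\tau,J)$, indexed by pairs of finite subsets of $\Z^d$, with the following properties. They depend on $\Lambda$ only through $X\cap\Lambda$, on $\tau$ only through its restriction to $X\setminus\Lambda$, and on $J$ only through the bonds contained in $X$. Moreover, almost surely:
\begin{enumerate}
\item\label{i:1} for every finite $\Lambda$ and every $\tau$,
\[
\log Z_\Lambda(\tau,J)=\sum_{X\cap\Lambda\ne\emptyset}\big[\Psi_{X,\Lambda}(\tau,J)+\Phi_{X,\Lambda}(\tau,J)\big];
\]
\item\label{i:2} $r_x<\infty$, and $\Psi_{X,\Lambda}(\cdot,J)=0$ whenever $x\in X$ and $\diam X>r_x$;
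\item\label{i:3}
$\displaystyle\sup_x\sum_{X\ni x}e^{\alpha\diam X}\sup_\Lambda\|\Phi_{X,\Lambda}(\cdot,J)\|_\infty\le C$.
\end{enumerate}
Conversely, suppose that for some $\beta$ and $h=0$ there are functions, depending on $\tau$ as above, which satisfy items \ref{i:1}--\ref{i:3}. Then $\beta\le\bc$. If \eqref{tail} holds as well, then $\beta<\bc$.
\end{theorem}

For integrable couplings the free energy $f(\beta,h):=\lim_n|B_n|^{-1}\EE\log Z_{B_n}$ exists and does not depend on the boundary conditions.

\begin{theorem}\label{t:free}
Assume that $J_e$ has moments of all orders. Then $f$ is infinitely differentiable on $(0,\bc)\times\R$. If $\beta<\bc$ and $\beta J_{\max}\ge\Kc$, the Taylor series of $f(\beta,\cdot)$ at $h=0$ has zero radius of convergence.
\end{theorem}

Items \ref{i:1}--\ref{i:3} are the conclusions of Theorem~1.1 in \cite{BCO}, where $\beta=1$. That theorem is a special case of Theorem~\ref{t:exp}, because $\bc>1$ whenever, for some $b\in[0,\Kc)$,
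\begin{equation}\label{q0}
\PP(J_e>b)<\frac{e^{2\Kc}-e^{2b}}{e^{2\Kc}+1},
\end{equation}
see the remark after Lemma~\ref{t:comp}. Besides reaching $\bc$, Theorem~\ref{t:exp} covers all dimensions, all fields, unbounded couplings, and all finite volumes instead of unions of large squares. It also adds the bound \eqref{tail}, with which the expansion holds if and only if $\beta<\bc$. We do not decide whether items \ref{i:1}--\ref{i:3} alone can hold at $\bc$. Theorem~\ref{t:free} proves the conjecture mentioned above in the entire Griffiths phase, which by the same remark is non--empty unless the couplings are constant.

Below, $C$ denotes a finite non--random constant whose value may change from line to line.

\section{The effective potential}\label{s:exp}

In this section we deduce Theorems~\ref{t:exp} and \ref{t:free} from Theorem~\ref{t:sharp}, whose proof is postponed to Sections~\ref{s:dec} and \ref{s:cut}. We write $\log Z_\Lambda$ as a telescopic sum over boxes. Each term is assigned to $\Phi$ or to $\Psi$ according to whether the couplings in its box are good or bad.

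\subsection{On mixing}

We use the inequality of Ding, Song, and Sun \cite[Theorem~1.1]{DSS}. Consider a finite ferromagnetic Ising system with arbitrary site--dependent fields in $[-\infty,\infty]$. The inequality states that the difference between the expectations of a spin under plus and minus boundary conditions is largest when all these fields vanish.

\begin{lemma}\label{t:mix}
Let $U\subset V$ be finite sets and $r\ge0$. Consider the Ising model in $V$ with any field and with couplings $K_e\in[0,\beta J_e]$. If the boundary conditions $\tau,\tau'$ agree on $B_r(y)\setminus V$ for every $y\in U$, then the two laws of $(\sigma_y)_{y\in U}$ are at total variation distance at most $\sum_{y\in U}M_{y,r}$.
\end{lemma}

\begin{proof}
Let $\tau^+:=\tau\vee\tau'$ and $\tau^-:=\tau\wedge\tau'$. Sample the four measures one spin at a time with common uniform variables. By the FKG inequality the samples for $\tau$ and $\tau'$ lie between those for $\tau^-$ and $\tau^+$. Hence the distance is at most $\sum_{y\in U}\frac12\big(\av{\sigma_y}^{\tau^+}_V-\av{\sigma_y}^{\tau^-}_V\big)$. The term of index $y$ can only increase if all spins outside $B_r(y)$ are frozen to $+1$ in the first expectation and to $-1$ in the second. The frozen spins in $B_r(y)\setminus V$ are the same in both, and act as infinite fields. By \cite{DSS} and the Griffiths inequalities the term is at most $M_{y,r}$.
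\end{proof}

\subsection{Good and bad boxes}

\begin{proof}[Proof of Theorem~\ref{t:exp}]
\emph{Step 1.} For a bond $e$ let $x_e$ be its lexicographically smaller endpoint. For $k\ge1$ and $t\in[0,1]$ let $\av{\cdot}_{x,k,t}$ be the Ising expectation on $B_k(x)$ with field $h$, with couplings $t\beta J$ on the bonds contained in $B_k(x)$, and with the spins of $B_k(x)\setminus\Lambda$ frozen to $\tau$. Set $a_{e,0}:=0$ and
\[
a_{e,k}:=\mathbf 1_{\{e\cap\Lambda\ne\emptyset\}}\,\beta J_e\int_0^1\av{\sigma_e}_{x_e,k,t}\,dt .
\]
For $k$ large the integrand is the expectation of $\sigma_e$ in $\Lambda$ with boundary condition $\tau$ and couplings $t\beta J$. Differentiating $\log Z_\Lambda(\tau,tJ)$ in $t$ we therefore get
\[
\log Z_\Lambda(\tau,J)=|\Lambda|\log(2\cosh h)+\sum_e\sum_{k\ge1}(a_{e,k}-a_{e,k-1}),
\]
with finitely many non--zero terms. Define
\[
U_{\{x\},\Lambda}:=\mathbf 1_{\{x\in\Lambda\}}\log(2\cosh h),\qquad
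U_{B_k(x),\Lambda}:=\sum_{e:\,x_e=x}(a_{e,k}-a_{e,k-1})\quad(k\ge1),
\]
and $U_{X,\Lambda}:=0$ for all other $X$. These functions depend on $\Lambda,\tau,J$ as required, vanish if $X\cap\Lambda=\emptyset$, and add up to $\log Z_\Lambda$.

\smallskip\noindent\emph{Step 2.} Let $k\ge3$. Conditionally on the spins outside $B_{k-2}(x)$, both $\av{\cdot}_{x,k,t}$ and $\av{\cdot}_{x,k-1,t}$ are Ising measures in $\Lambda\cap B_{k-2}(x)$ with the same couplings. Their boundary conditions agree on $B_{k-2}(x)\setminus\Lambda$. Lemma~\ref{t:mix} gives, for all $\Lambda$, $\tau$, and $h$,
\[
|U_{B_k(x),\Lambda}|\le W_{x,k}:=2\beta\sum_{e:\,x_e=x}J_e\sum_{y\in e}M_{y,k-3}.
\]
Note that $W_{x,k}$ involves only bonds contained in $B_k(x)$. By Theorem~\ref{t:sharp} there is $\gamma>0$ such that $m_n(\beta)\le Ce^{-3\gamma n}$. Call the box $B_k(x)$ \emph{good} if $k\ge3$ and $W_{x,k}\le e^{-\gamma k}$, and \emph{bad} otherwise. By the Markov and Cauchy--Schwarz inequalities, for $k\ge3$,
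\[
\PP\big(B_k(x)\text{ is bad}\big)\le e^{\gamma k/2}\,\EE W_{x,k}^{1/2}
\le Ce^{\gamma k/2}\big(m_{k-3}(\beta)\,\EE J_e\big)^{1/2}\le Ce^{-\gamma k}.
\]
Let $\Phi_{X,\Lambda}$ equal $U_{X,\Lambda}$ if $X$ is a good box and zero otherwise, and set $\Psi:=U-\Phi$. Let $r_x$ be the supremum of the diameters of the bad boxes containing $x$. A site belongs to $(2k+1)^d$ boxes of diameter $2k$. Hence \eqref{tail} and items \ref{i:1}--\ref{i:3} hold with $\alpha=\gamma/4$.

\smallskip\noindent\emph{Step 3.} For the converse take $h=0$ and $\Lambda=B_n\setminus\{0\}$, $n\ge1$. Let $Z^{ab}$ be the partition function with spin $a$ at the origin and spins $b$ outside $B_n$. By spin--flip symmetry
\[
4M_{0,n}\le 2\log\frac{1+M_{0,n}}{1-M_{0,n}}=\log\frac{Z^{++}Z^{--}}{Z^{+-}Z^{-+}} .
\]
Expand the right--hand side by item~\ref{i:1}. Only sets $X$ which contain the origin and meet $B_n^{\mathrm c}$ contribute. By items \ref{i:2} and \ref{i:3} we have $M_{0,n}\le Ce^{-\alpha n}$ as soon as $r_0\le n$. Thus $m_n(\beta)\le Ce^{-\alpha n}+\PP(r_0>n)$. This tends to zero, so $\beta\le\bc$. Under \eqref{tail} the convergence is exponential, and the second part of Theorem~\ref{t:sharp} yields $\beta<\bc$.
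\end{proof}

\subsection{The Griffiths singularity}

Smoothness is obtained, as usual, by bounding truncated correlations, compare \cite{DKP}. The singularity comes from the Lee--Yang theorem, as in \cite{Gr,Su}; we apply it to the magnetization of a single site.

\begin{proof}[Proof of Theorem~\ref{t:free}]
Let $f_n:=|B_n|^{-1}\EE\log Z^\fr_{B_n}$.

\smallskip\noindent\emph{Step 1.} Fix $\beta'<\bc$ and let $\beta\le\beta'$. A derivative of order $k$ of $\log Z^\fr_{B_n}$ in $(\beta,h)$ is a sum of joint cumulants of $k$ observables of the form $\sigma_x$ or $\sigma_e$. Each cumulant is multiplied by the couplings $J_e$ of the bonds involved. Let $Y$ be the union of the $k$ supports and $D:=\diam Y$, and suppose that $r:=\lceil D/k\rceil-2\ge0$. Since $k(r+1)<D$, the observables split into two non--empty groups whose supports are at distance larger than $r$.

Condition on the spins of one group and apply Lemma~\ref{t:mix}. The joint law of the two groups is then within $\sum_{y\in Y}M_{y,r}$ of the product of its marginals. The cumulant is a polynomial in the moments which vanishes for the product law, so its modulus is at most $C_k\sum_{y\in Y}M_{y,r}$. By the Cauchy--Schwarz inequality and $M_{y,r}\le1$, the corresponding term has expected modulus at most $C_k\,m_r(\beta')^{1/2}$. For terms with $r<0$ we use the bound $C_k$.

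There are at most $C_k|B_n|(D+1)^{dk}$ terms with a given $D$. By Theorem~\ref{t:sharp}, each derivative of $f_n$ of order $k\ge1$ is thus bounded on $(0,\beta']\times\R$, uniformly in $n$. The Arzel\`a--Ascoli theorem shows that $f$ is infinitely differentiable and that the derivatives of $f_n$ converge to those of $f$.

\smallskip\noindent\emph{Step 2.} Fix $J$ and $x\in B_n$, and regard $g(h):=\av{\sigma_x}^\fr_{B_n}$ as a function of complex $h$. The Lee--Yang theorem \cite{LY} states that the partition function does not vanish when all the site fields have positive real part. Put the field $h'$ at $x$ and $h$ elsewhere, and write the partition function as $A(h)e^{h'}+B(h)e^{-h'}$. Let $\operatorname{Re}h>0$. Letting $h'\to+\infty$, Hurwitz's theorem gives $A(h)\ne0$. The absence of zeros with $\operatorname{Re}h'>0$ then gives $|B(h)|\le|A(h)|$. Hence
\[
g(h)=\frac{A(h)-B(h)e^{-2h}}{A(h)+B(h)e^{-2h}}
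\]
has positive real part in the right half--plane. Moreover $g$ is odd, analytic near $0$, and takes values in $[-1,1]$ on $\R$. The Nevanlinna representation of $w\mapsto ig(-iw)$ therefore reads
\[
g(h)=\int\frac{h}{h^2+\theta^2}\,\rho(d\theta),
\]
where $\rho$ is a positive measure on $(0,\infty)$ vanishing near $0$. Set
\[
\chi:=g'(0)=\int\theta^{-2}\rho(d\theta)=\sum_{y\in B_n}\av{\sigma_x\sigma_y}^\fr_{B_n}\Big|_{h=0},\qquad b:=4/\chi .
\]
We have $\int_{\theta\ge b}\theta^{-2}\rho(d\theta)\le2g(b)/b\le\chi/2$. Consequently
\begin{equation}\label{LY}
\frac{(-1)^kg^{(2k+1)}(0)}{(2k+1)!}=\int\theta^{-2k-2}\rho(d\theta)\ge b^{-2k}\,\frac\chi2=2\Big(\frac\chi4\Big)^{2k+1}.
\end{equation}

Let $R>0$. The susceptibility of the homogeneous model diverges as $K\uparrow\Kc$ \cite{Si}. So there are $K<\Kc$ and $\ell$ such that $\sum_{y\in B_\ell}\av{\sigma_0\sigma_y}^\fr_{B_\ell}\ge4R$ for the constant coupling $K$. Since $\beta J_{\max}\ge\Kc$, all bonds in $B_\ell(x)$ satisfy $\beta J_e\ge K$ with some probability $p_R>0$. On this event $\chi\ge4R$, provided $B_\ell(x)\subset B_n$. Averaging \eqref{LY} over $x$ and $J$ and letting $n\to\infty$, we get
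\[
(-1)^k\partial_h^{2k+2}f(\beta,0)\ge2p_R\,(2k+1)!\,R^{2k+1}\qquad\text{for all }k .
\]
The radius of convergence is at most $1/R$, and $R$ is arbitrary.
\end{proof}

\section{Decay of the boundary influence}\label{s:dec}

In this section we prove Theorem~\ref{t:sharp}, using a probability estimate which is established in Section~\ref{s:cut}. From now on $h=0$.

We recall some standard facts, see \cite{G}. Let $G$ be a finite graph with edge set $E$, multiple edges being allowed, and let $K_e\ge0$ be couplings. The random--cluster measure with weights $v_e=e^{2K_e}-1$ is the probability
\[
\phi(\omega)\propto2^{k(\omega)}\prod_{e\in E}v_e^{\omega_e},\qquad\omega\in\{0,1\}^E,
\]
where $k(\omega)$ is the number of clusters formed by the \emph{open} edges, those with $\omega_e=1$. One has $\av{\sigma_a\sigma_b}=\phi(a\leftrightarrow b)$. The measure $\phi$ satisfies the FKG inequality. Its conditional law given some of the edges is stochastically increasing in the states of those edges and in the weights. Plus boundary conditions in $\Lambda$ correspond to the \emph{wired} graph, in which $\Lambda^{\mathrm c}$ is contracted to one vertex $\mathfrak g$. In particular $M_{x,n}=\phi(x\leftrightarrow\mathfrak g)$ is a two--point function.

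We also need two correlation inequalities. Let $\partial S$ be the set of sites of $S$ with a neighbor outside $S$. The Simon--Lieb inequality \cite{Si,Li} states that, for arbitrary non--negative couplings and $x\in S\subset\Lambda$,
\begin{equation}\label{SL}
\av{\sigma_x}^+_\Lambda\le\sum_{y\in\partial S}\av{\sigma_x\sigma_y}^\fr_S\,\av{\sigma_y}^+_\Lambda .
\end{equation}
Next, let $\av{\cdot}$ and $\av{\cdot}'$ be two Ising systems on the same finite set, whose couplings and fields satisfy $|K'_e|\le K_e$ and $|h'_x|\le h_x$. With $\sigma_A:=\prod_{x\in A}\sigma_x$, the Lebowitz inequality \cite{Le} states that
\begin{equation}\label{Leb}
\av{\sigma_A\sigma_B}-\av{\sigma_A\sigma_B}'\ge\big|\av{\sigma_A}\av{\sigma_B}'-\av{\sigma_A}'\av{\sigma_B}\big| .
\end{equation}

\subsection{A finite--size criterion}

Criteria of the following kind are classical, compare \cite{CCFS}.

\begin{lemma}\label{t:fs}
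If $(2N+1)^dm_N(\beta)<\varepsilon_d$ for some $N\ge2$, then $m_n(\beta)$ decays exponentially and $\beta<\bc$.
\end{lemma}

\begin{proof}
Let $n\ge2N$ and $k:=\lfloor n/N\rfloor-1$, and consider the wired measure on $B_n$. For $z\in N\Z^d$ with $B_{2N}(z)\subset B_n$, let $A_z$ be the event that some $x\in B_N(z)$ is joined by an open path to $B_N(x)^{\mathrm c}$. It depends only on the bonds meeting $B_{2N}(z)$. Given all other bonds, its probability is at most $W_z:=\sum_{x\in B_N(z)}M_{x,N}$. The variable $W_z$ also depends only on the bonds meeting $B_{2N}(z)$.

Suppose that $0\leftrightarrow\mathfrak g$. Round down to $N\Z^d$ the sites of an open path from $0$ to $B_n^{\mathrm c}$, and erase loops. This gives a self--avoiding nearest--neighbor path $z_1=0,\dots,z_k$ in $N\Z^d$ along which all the events $A_{z_i}$ occur. There are at most $(2d)^k$ such paths. Each contains at least $5^{-d}k$ points congruent modulo $5N$, and the sets of bonds attached to these points are disjoint. By successive conditioning and the independence of the corresponding $W_z$,
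\[
m_n(\beta)\le(2d)^k(\EE W_0)^{5^{-d}k}\le e^{-k}.
\]
Finally $m_N$ is continuous in $\beta$. The hypothesis thus holds at some $\beta'>\beta$, whence $\beta<\beta'\le\bc$.
\end{proof}

\subsection{Reduction to bounded weights}

The next lemma is the one--bond comparison of \cite{ACCN}.

\begin{lemma}\label{t:comp}
Let $v$ and $v'$ be two families of i.i.d.\ non--negative weights on a finite graph, and assume that
\[
\EE\frac{v_e}{v_e+\kappa}\le\EE\frac{v'_e}{v'_e+\kappa}\qquad\text{for all }\kappa\in[1,2].
\]
Then $\EE\phi_v(F)\le\EE\phi_{v'}(F)$ for every increasing function $F$.
\end{lemma}

\begin{proof}
Fix all weights except $v_e$. Closing $e$ increases $k(\omega)$ by $0$ or $1$. Hence $\phi(\omega_e=1)=v_e/(v_e+\kappa)$, where $\kappa\in[1,2]$ does not depend on $v_e$. The conditional expectations $F_i:=\phi(F\,|\,\omega_e=i)$ do not depend on $v_e$ either, and $F_1\ge F_0$. Since $\phi(F)=F_0+(F_1-F_0)\,v_e/(v_e+\kappa)$, it is enough to change the law of the weights one edge at a time.
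\end{proof}

\noindent\emph{Remark.} Let $v_e(\beta):=e^{2\beta J_e}-1$, $G_\beta(\kappa):=\EE[v_e(\beta)/(v_e(\beta)+\kappa)]$, and $v_{\mathrm c}:=e^{2\Kc}-1$. Suppose that $G_\beta(\kappa)<v_{\mathrm c}/(v_{\mathrm c}+\kappa)$ on $[1,2]$. By continuity and the lemma, the model at a slightly larger $\beta$ is dominated by a subcritical homogeneous one, so that $\beta<\bc$. The condition holds for small $\beta$. It holds for $\beta=\Kc/J_{\max}$ if $J_e$ is bounded and not constant. It holds for $\beta=1$ under \eqref{q0}, because $1-G_1(\kappa)\ge\PP(J_e\le b)\,\kappa/(e^{2b}-1+\kappa)$.

\medskip
Fix now $\beta<\beta''<\beta'<\bc$. We exclude the trivial case $J\equiv0$, so that $G_\beta<G_{\beta''}<G_{\beta'}$ on $[1,2]$, with uniformly positive gaps. Let $\xi_e$ be $\log v_e(\beta'')$ truncated to the interval $[-L,L]$, and let $g_\kappa(x):=e^x/(e^x+\kappa)$. Then $|\EE g_\kappa(\xi_e+s)-G_{\beta''}(\kappa)|\le2e^{-L}+s/4$ for $s\ge0$. We can therefore choose $L\ge1$ and $\delta\in(0,1/14]$ such that
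\[
G_\beta(\kappa)\le\EE g_\kappa(\xi_e),\qquad\EE g_\kappa(\xi_e+14\delta)\le G_{\beta'}(\kappa)\qquad\text{for all }\kappa\in[1,2].
\]
For $s\in[0,14\delta]$ we call \emph{model $s$} the model with weights $e^{\xi_e+s}$, that is, with couplings $K_e(s)=\frac12\log(1+e^{\xi_e+s})$. We write $\phi_s$, $\av{\cdot}_s$, and $M_{x,n}(s)$ for the corresponding objects, and $\hat m_n(s):=\EE M_{0,n}(s)$. By Lemma~\ref{t:comp},
\begin{equation}\label{sand}
m_n(\beta)\le\hat m_n(0),\qquad\hat m_n(14\delta)\le m_n(\beta')\longrightarrow0 .
\end{equation}
With $c_0:=g_2(-L)$ we have
\begin{equation}\label{ell}
\phi_s(\omega_e=1)\ge c_0,\qquad\frac{d}{ds}K_e(s)\ge\frac{c_0}2,\qquad0<K_e(s)\le L+1 .
\end{equation}

The following estimate, proven in Section~\ref{s:cut}, controls the exceptional sites. Its essential features are that $p$ is arbitrary and that the constant does not depend on the graph.

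\begin{proposition}\label{t:key}
For each $p\ge1$ and $\varepsilon\in(0,1)$ there is $C=C(p,\varepsilon,L,\delta)$ with the following property. Let $a\ne b$ be vertices of a finite connected graph carrying i.i.d.\ variables $\xi_e\in[-L,L]$, and set $T_s:=\av{\sigma_a\sigma_b}_s$. Then
\begin{align}
\PP(T_s>\varepsilon)&\le C\,(\EE T_{s+3\delta})^p&&\text{for }s\in[0,11\delta],\label{up}\\
\EE\big(T_{s+4\delta}^{-p}\big)&\le C\,(\EE T_s)^{-C}&&\text{for }s\in[0,10\delta].\label{low}
\end{align}
\end{proposition}

\subsection{Slow decay implies order}

We use \eqref{Leb} in the way it is used in \cite{Le} to compare boundary conditions and in \cite{LP} to bound the surface tension. The pointwise lower bounds which these arguments require are provided by \eqref{low}.

\begin{lemma}\label{t:slow}
If $\hat m_n(4\delta)=n^{-o(1)}$ as $n\to\infty$, then $\inf_n\hat m_n(14\delta)>0$.
\end{lemma}

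\begin{proof}
We first bound from below the averaged two--point function, then the quenched one, and finally the magnetization.

\smallskip\noindent\emph{Step 1.} For $z\in\Z^d\setminus\{0\}$ let $r:=\sum_i|z_i|$ and $n:=r^2$. We claim that
\begin{equation}\label{two}
\EE\av{\sigma_0\sigma_z}^\fr_{B_{2n},9\delta}\ge r^{-o(1)}\qquad\text{as }r\to\infty .
\end{equation}
For $e\subset B_n$ let $\Delta_e(s):=\av{\sigma_e}^+_{B_n,s}-\av{\sigma_e}^\fr_{B_n,s}\ge0$. By \eqref{ell}, the function $\log(Z^+_{B_n}/Z^\fr_{B_n})$ has modulus at most $Cn^{d-1}$, and its derivative in $s$ is at least $\frac{c_0}2\sum_e\Delta_e(s)$. Hence
\[
\int_{8\delta}^{9\delta}\sum_{e\subset B_n}\EE\Delta_e(s)\,ds\le Cn^{d-1}.
\]
Let $\pi$ be a path of $r$ bonds from $0$ to $z$. For $r\ge2$ its translates $x+\pi$ with $|x|\le n/2$ lie in $B_n$, and each bond belongs to at most $r$ of them. So there are non--random $x$ and $s\in[8\delta,9\delta]$ such that $\sum_{e\in x+\pi}\EE\Delta_e(s)\le Cr/n=C/r$. By the Markov inequality, with probability tending to one,
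\begin{equation}\label{ev1}
\sum_{e\in x+\pi}\Delta_e(s)\le r^{-1/2}.
\end{equation}
Fix $\varepsilon\in(0,1/8)$. For $y\in B_n$ we have $\av{\sigma_y}^+_{B_n,s}\ge M_{y,2n}(8\delta)$. By \eqref{low} with $p=3/\varepsilon$ and the hypothesis,
\[
\PP\big(M_{y,2n}(8\delta)<r^{-\varepsilon}\big)\le Cr^{-3}\,\hat m_{2n}(4\delta)^{-C}=r^{-3+o(1)}.
\]
Thus, with probability tending to one,
\begin{equation}\label{ev2}
\av{\sigma_y}^+_{B_n,s}\ge r^{-\varepsilon}\qquad\text{for all sites }y\text{ of }x+\pi .
\end{equation}

Assume \eqref{ev1} and \eqref{ev2}. By the Griffiths inequalities $\av{\sigma_x\sigma_y}^+_{B_n,s}\ge r^{-2\varepsilon}$ along the path. Let $u_y:=\av{\sigma_x\sigma_y}^\fr_{B_n,s}/\av{\sigma_x\sigma_y}^+_{B_n,s}$, so that $u_x=1$. For a bond $e=\{y,y'\}$ of the path, apply \eqref{Leb} with $\sigma_A=\sigma_x\sigma_y$ and $\sigma_B=\sigma_x\sigma_{y'}$. This gives $|u_y-u_{y'}|\le r^{4\varepsilon}\Delta_e(s)$. Hence $u_{x+z}\ge1-r^{4\varepsilon-1/2}\ge1/2$ for $r$ large.

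We conclude that $\EE\av{\sigma_x\sigma_{x+z}}^\fr_{B_n,s}\ge r^{-2\varepsilon}/4$ for $r$ large. Since $B_n\subset B_{2n}(x)$, $s\le9\delta$, and $\varepsilon$ is arbitrarily small, \eqref{two} follows by monotonicity and translation invariance.

\smallskip\noindent\emph{Step 2.} By \eqref{two} and \eqref{low} with $p=2d+2$,
\[
\PP\big(\av{\sigma_0\sigma_z}^\fr_{B_{2n},13\delta}<r^{-1/2}\big)\le r^{-d-1+o(1)},
\]
which is summable over $z$. All these correlations are positive. By the Borel--Cantelli lemma and the Griffiths inequalities, almost surely there is $c_*=c_*(\xi)\in(0,1]$ such that
\begin{equation}\label{que}
\av{\sigma_0\sigma_z}^+_{B_N,s}\ge c_*(1+|z|)^{-1/2}\qquad\text{for all }N\ge1,\ z\in B_N,\ s\in[13\delta,14\delta].
\end{equation}

\smallskip\noindent\emph{Step 3.} Fix such a $\xi$, and let $N\ge1$ and $s\in[13\delta,14\delta]$. Let $\av{\cdot}_\pm$ be $\av{\cdot}^+_{B_N,s}$ conditioned on $\sigma_0=\pm1$. Set $w_y:=\av{\sigma_y}_+$ and, changing notation, $u_y:=\av{\sigma_y}_-/w_y$. Then $u_0=-1$, $u_y=1$ outside $B_N$, and $|u_y|\le1$ by the FKG inequality and spin--flip symmetry. By \eqref{que} and the Griffiths inequalities, $w_y\ge c_*(1+|y|)^{-1/2}$ for all $y\in\Z^d$. For every bond $e=\{y,y'\}$ we have
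\[
\av{\sigma_e}_+-\av{\sigma_e}_-\ge w_yw_{y'}|u_y-u_{y'}| .
\]
Indeed, this is \eqref{Leb} if $e\subset B_N\setminus\{0\}$, and it is an identity otherwise.

The function $F(s):=\log\frac{1+M_{0,N}(s)}{1-M_{0,N}(s)}$ is the logarithm of the ratio of the two conditioned partition functions. With $S_t:=\{y:u_y\le t\}$, we get from \eqref{ell}
\begin{equation}\label{coarea}
F'(s)\ge\frac{c_0}2\sum_{\{y,y'\}}w_yw_{y'}|u_y-u_{y'}|
=\frac{c_0}2\int_{-1}^1\sum_{\{y,y'\}:\ y\in S_t,\ y'\notin S_t}w_yw_{y'}\,dt ,
\end{equation}
where the sums run over bonds. For $|t|<1$ the set $S_t$ is finite and contains the origin. Let $S$ be the connected component of the origin in $S_t$, and let $R:=\max_{y\in S}|y|$. Some coordinate takes at least $R+1$ values on $S$. For each value pick a site of $S$, and move from it in another coordinate direction until leaving $S$; here we use $d\ge2$. This produces $R+1$ distinct bonds from $S_t$ to its complement, all contained in $B_{R+1}$.

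The last sum in \eqref{coarea} is therefore at least $c_*^2(R+1)/(R+2)\ge c_*^2/2$. Since $F\ge0$, we obtain $F(14\delta)\ge c_0c_*^2\delta/2$ for every $N$. Thus $\inf_NM_{0,N}(14\delta)>0$ almost surely, and the lemma follows.
\end{proof}

\subsection{From polynomial to exponential decay}

Once exceptional sites are excluded by \eqref{up}, the argument of Duminil-Copin and Tassion \cite{DT} can be run in a fixed environment.

\begin{lemma}\label{t:fast}
If there is $a>0$ such that $\hat m_n(4\delta)\le n^{-a}$ for infinitely many $n$, then $\liminf_NN^d\,\hat m_N(0)=0$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let
\[
\Gamma_{x,n}(s):=\min_{S:\ x\in S\subset B_n(x)}\ \sum_{y\in\partial S}\av{\sigma_x\sigma_y}^\fr_{S,s},\qquad\varepsilon:=c_0\delta/4 .
\]
We show that $M_{x,n}(\delta)\le\varepsilon$ implies $\Gamma_{x,n}(0)\le1/2$.

On the wired box $B_n(x)$ let $A:=\{x\leftrightarrow\mathfrak g\}$, and let $A^e$ be the event that $A$ occurs once $e$ is opened. Since $A^e$ is increasing and $\omega_e=0$ on $A^e\setminus A$,
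\[
\operatorname{Cov}(\mathbf 1_A,\omega_e)=\operatorname{Cov}(\mathbf 1_{A^e},\omega_e)+\phi_s(\omega_e=1)\,\phi_s(A^e\setminus A)\ge c_0\,\phi_s(A^e\setminus A).
\]
Let $\mathcal S$ be the set of sites of $B_n(x)$ not connected to $\mathfrak g$. Given $\mathcal S=S$, the bonds inside $S$ have the random--cluster law of the graph $S$ with free boundary conditions. If $x$ is connected in $S$ to $y\in\partial S$, then $A^e\setminus A$ occurs for a bond $e$ from $y$ to $S^{\mathrm c}$. Therefore
\begin{align*}
\frac{d}{ds}M_{x,n}(s)=\sum_e\operatorname{Cov}(\mathbf 1_A,\omega_e)
&\ge c_0\sum_{S\ni x}\phi_s(\mathcal S=S)\sum_{y\in\partial S}\av{\sigma_x\sigma_y}^\fr_{S,s}\\
&\ge c_0\big(1-M_{x,n}(s)\big)\Gamma_{x,n}(0).
\end{align*}
If $M_{x,n}(\delta)\le\varepsilon$, integration over $[0,\delta]$ gives $\varepsilon\ge c_0\delta\,\Gamma_{x,n}(0)/2$, as claimed.

\smallskip\noindent\emph{Step 2.} Take $n$ as in the hypothesis and $N:=n^2$. Apply \eqref{up} with $s=\delta$ and $p$ so large that $ap\ge4d+1$. Outside an event of probability at most $C|B_N|n^{-4d-1}=o(N^{-d})$, we have $M_{x,n}(\delta)\le\varepsilon$ for all $x\in B_N$. In that case Step~1 and \eqref{SL} give
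\[
\av{\sigma_x}^+_{B_N,0}\le\frac12\max_{y\in B_n(x)}\av{\sigma_y}^+_{B_N,0}\qquad\text{for }|x|\le N-n .
\]
Iterating $n$ times from the origin we find $M_{0,N}(0)\le2^{-n}$. Hence $\hat m_N(0)\le2^{-n}+o(N^{-d})$ along these values of $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Let $\beta<\bc$. By \eqref{sand} the conclusion of Lemma~\ref{t:slow} is false. Its hypothesis is then false too, which is to say that the hypothesis of Lemma~\ref{t:fast} holds. Using \eqref{sand} again we get $\liminf_NN^dm_N(\beta)=0$, and Lemma~\ref{t:fs} gives exponential decay. The statement for $\beta\ge\bc$ follows directly from Lemma~\ref{t:fs}.
\end{proof}

\section{Geometry of cuts}\label{s:cut}

It remains to prove Proposition~\ref{t:key}. The idea behind \eqref{up} is the following. If $\EE T$ is small, a typical configuration contains a number of order $\log(1/\EE T)$ of disjoint closed sets separating $a$ from $b$. For $T$ to be of order one, almost all of them must be crossed by at least $t$ open edges, where $t$ is as large as we like. This requires changing a number of edges of order $t\log(1/\EE T)$, and the cost is exponential in that number.

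We fix the graph, with edge set $E$. Let $\nu$ be the law of $\xi_e$ and let $\QQ_s:=\EE\phi_s$ be the averaged measure. All values of the parameter below lie in $[0,14\delta]$. We set
\[
\eta:=\min\big\{g_\kappa(x+\delta/2)-g_\kappa(x):\ \kappa\in[1,2],\ |x|\le L+1\big\}\in(0,1).
\]
We begin with a standard form of the sprinkling technique of \cite{ACCFR,GP}.

\begin{lemma}\label{t:spr}
Fix $\xi$. Let $\zeta$ be a family of i.i.d.\ Bernoulli variables of mean $\eta$, independent of $\omega$. If $\omega$ has law $\phi_s$, the law of $\omega\vee\zeta$ is dominated by $\phi_{s+\delta}$. If $\omega$ has law $\phi_{s+\delta}$, the law of $\omega\wedge(1-\zeta)$ dominates $\phi_s$.
\end{lemma}

\begin{proof}
Sample $\phi_s$ and $\phi_{s+\delta}$ together, one edge at a time, and suppose that so far the first sample lies below the second. The conditional probability that the next edge $e$ is open in the first sample is $q=g_\kappa(\xi_e+s)$ for some $\kappa\in[1,2]$. By monotonicity, in the second sample it is $q'\ge g_\kappa(\xi_e+s+\delta)\ge q+\eta$. Thus $q+\eta(1-q)\le q'$ and $q\le(1-\eta)q'$. In either statement we can therefore draw $\omega_e$ and an independent $\zeta_e$, and then draw the edge of the other sample so that the required order is preserved.
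\end{proof}

Let $\|\omega-\omega'\|$ be the number of edges on which two configurations differ. For a non--empty event $A$ let $H_A(\omega):=\min_{\omega'\in A}\|\omega-\omega'\|$. For non--random weights the next lemma is the inequality of Grimmett and Piza \cite{GP}, see also \cite[Section~2.5]{G}, and \cite{CMT} for its use in counting disjoint paths. We need it for the averaged measure, and it is here that the independence of the couplings plays its main role.

\begin{lemma}\label{t:conc}
Let $c_1:=\eta\delta/(4L)$. For every non--empty event $A$,
\begin{align}
\QQ_s(A)&\le\exp\{-c_1\QQ_{s+\delta}(H_A)\}&&\text{if $A$ is increasing,}\label{inc}\\
\QQ_{s+\delta}(A)&\le\exp\{-c_1\QQ_s(H_A)\}&&\text{if $A$ is decreasing.}\label{decr}
\end{align}
\end{lemma}

\begin{proof}
Let $A$ be increasing. Then $H:=H_A$ is decreasing, and changes by at most one when an edge is flipped.

\smallskip\noindent\emph{Step 1.} Fix $\xi\in[-L,L]^E$. For $u\in[0,\delta/2]$ let $\phi^u$ be the probability proportional to $e^{-uH}\phi_s$. Given all other edges, the odds that an edge is open under $\phi^u$ are at most $e^u$ times those under $\phi_s$. They are thus at most those under $\phi_{s+\delta/2}$, which are increasing in the other edges. By Holley's criterion $\phi^u$ is dominated by $\phi_{s+\delta/2}$. Hence
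\begin{equation}\label{GP}
\psi(\xi):=\log\phi_s(A)\le\log\phi_s\big(e^{-\delta H/2}\big)=-\int_0^{\delta/2}\phi^u(H)\,du\le-\frac\delta2\,\phi_{s+\delta/2}(H).
\end{equation}

\smallskip\noindent\emph{Step 2.} We have $\partial\psi/\partial\xi_e=\phi_s(\omega_e\,|\,A)-\phi_s(\omega_e)\in[0,1]$. So $\psi$ is increasing, with oscillation at most $2L$ in each variable. Let $\theta:=\eta/(2L)<1$. For $u\in[0,\theta]$ let $\PP^u$ be the probability proportional to $e^{u\psi}\nu^{\otimes E}$. Since $\psi\le0$,
\begin{equation}\label{herbst}
\log\QQ_s(A)=\log\EE e^\psi\le\log\EE e^{\theta\psi}=\int_0^\theta\EE^u\psi\,du .
\end{equation}
Under $\PP^u$, the law of $\xi_e$ given all other variables has density at least $e^{-2L\theta}\ge1-\eta$ with respect to $\nu$. By averaging, the same is true given any subset of the other variables. Any such law is dominated by $\nu^+:=(1-\eta)\nu+\eta\,\mathsf D_L$, where $\mathsf D_L$ is the unit mass at $L$. Sampling the variables in sequence, we see that $\PP^u$ is dominated by $(\nu^+)^{\otimes E}$, whose expectation we denote by $\EE^+$. By \eqref{GP},
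\[
\EE^u\psi\le\EE^+\psi\le-\frac\delta2\,\EE^+\phi_{s+\delta/2}(H).
\]
For all $\kappa\in[1,2]$, the definition of $\eta$ gives
\[
\EE^+g_\kappa(\xi_e+s+\delta/2)\le\EE g_\kappa(\xi_e+s+\delta/2)+\eta\le\EE g_\kappa(\xi_e+s+\delta).
\]
As $H$ is decreasing, Lemma~\ref{t:comp} yields $\EE^+\phi_{s+\delta/2}(H)\ge\QQ_{s+\delta}(H)$. Inserting these bounds in \eqref{herbst} we obtain \eqref{inc}.

\smallskip\noindent\emph{Step 3.} If $A$ is decreasing, then $H$ is increasing and all orders are reversed. The tilt of $\phi_{s+\delta}$ by $e^{-uH}$ dominates $\phi_{s+\delta/2}$, so that $\psi:=\log\phi_{s+\delta}(A)\le-\frac\delta2\phi_{s+\delta/2}(H)$. This function $\psi$ is decreasing, and $\PP^u$ dominates the product of the measures $\nu^-:=(1-\eta)\nu+\eta\,\mathsf D_{-L}$. Finally $\EE^-g_\kappa(\xi_e+s+\delta/2)\ge\EE g_\kappa(\xi_e+s)$, whence $\EE^-\phi_{s+\delta/2}(H)\ge\QQ_s(H)$. This proves \eqref{decr}.
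\end{proof}

A \emph{cut} is a set of edges which meets every path from $a$ to $b$. Cuts are non--empty, since the graph is connected. For an integer $t\ge0$, let $\NN_t(\omega)$ be the largest number of pairwise disjoint cuts each of which contains at most $t$ open edges. This is a decreasing function of $\omega$.

\begin{lemma}\label{t:cuts}
For all $t\ge1$ and all configurations $\omega,\omega'$,
\begin{equation}\label{ham}
\|\omega-\omega'\|\ge\NN_t(\omega)-\NN_t(\omega'),\qquad
\|\omega-\omega'\|\ge t\,\big(\NN_0(\omega)-\NN_t(\omega')\big).
\end{equation}
Moreover, for every $\xi$,
\begin{equation}\label{TN}
T_{s+\delta}\ge\phi_s\big(\eta^{\NN_0}\big),\qquad T_s\le\phi_{s+\delta}\big(\exp\{-\eta^t\NN_t\}\big).
\end{equation}
\end{lemma}

\begin{proof}
Flipping an edge affects at most one cut of a disjoint family, which gives the first bound in \eqref{ham}. For the second, take $\NN_0(\omega)$ disjoint cuts which are closed in $\omega$. All but at most $\NN_t(\omega')$ of them contain more than $t$ edges open in $\omega'$.

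Let $D(y)$ be the least number of closed edges on a path from $a$ to $y$. Across an edge $D$ changes by at most one, and across an open edge it does not change. So the edge boundaries of the sets $\{D\le j\}$, $0\le j<D(b)$, are disjoint closed cuts. Hence $D(b)\le\NN_0$, and $a$ can be connected to $b$ by opening at most $\NN_0$ edges. The first part of Lemma~\ref{t:spr} gives the first bound in \eqref{TN}.

Finally, close each edge independently with probability $\eta$. Each cut of a family realizing $\NN_t$ then becomes entirely closed with probability at least $\eta^t$, independently of the others. The second part of Lemma~\ref{t:spr} gives the second bound in \eqref{TN}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{t:key}]
Choose an integer $t\ge1$ such that $e^{-c_1t}\le\eta^p/2$.

We first prove \eqref{up}. Let $j:=\eta^{-t}\log(2/\varepsilon)$ and consider the increasing event $A:=\{\NN_t\le j\}$. By \eqref{TN} we have $T_s\le\varepsilon/2+\phi_{s+\delta}(A)$, so that
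\[
\PP(T_s>\varepsilon)\le\frac2\varepsilon\,\QQ_{s+\delta}(A).
\]
We may assume $A\ne\emptyset$. By \eqref{ham} we have $H_A\ge t(\NN_0-j)$. By \eqref{TN} and Jensen's inequality, $\eta^{\QQ_{s+2\delta}(\NN_0)}\le\EE T_{s+3\delta}$. Hence \eqref{inc} gives
\[
\QQ_{s+\delta}(A)\le e^{c_1tj}\,e^{-c_1t\,\QQ_{s+2\delta}(\NN_0)}\le e^{c_1tj}\,(\EE T_{s+3\delta})^p,
\]
which proves \eqref{up}.

We turn to \eqref{low}. Let $\lambda:=\log(2/\EE T_s)$ and now $A:=\{\NN_t\le\eta^{-t}\lambda\}$. Averaging the second bound in \eqref{TN} we get $2e^{-\lambda}\le e^{-\lambda}+\QQ_{s+\delta}(A)$, that is, $\QQ_{s+\delta}(A)\ge e^{-\lambda}$. By \eqref{ham} we have $H_A\ge\NN_t-\eta^{-t}\lambda$. Thus \eqref{inc} yields
\[
\bar n:=\QQ_{s+2\delta}(\NN_t)\le(\eta^{-t}+c_1^{-1})\,\lambda .
\]
For an integer $j\ge0$ consider the decreasing event $A_j:=\{\NN_0\ge j\}$. If it is non--empty, then $H_{A_j}\ge t(j-\NN_t)$ by \eqref{ham}. So \eqref{decr} gives $\QQ_{s+3\delta}(A_j)\le e^{-c_1t(j-\bar n)}$ for all $j$. By \eqref{TN}, Jensen's inequality, and the choice of $t$,
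\[
\EE\big(T_{s+4\delta}^{-p}\big)\le\QQ_{s+3\delta}\big(\eta^{-p\NN_0}\big)
\le e^{c_1t\bar n}\sum_{j\ge0}\big(\eta^{-p}e^{-c_1t}\big)^j
\le2\Big(\frac{2}{\EE T_s}\Big)^{t(1+c_1\eta^{-t})},
\]
which is \eqref{low}.
\end{proof}

\end{document}
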